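\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{co}[te]{Corollary}
\newtheorem{pr}[te]{Proposition}
\newtheorem{qu}[te]{Question}
\theoremstyle{remark}
\newtheorem{re}[te]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\D{{\mathbb D}}
\def\P{{\mathbb P}}
\def\Ic{{\mathcal I}}
\def\Vc{{\mathcal V}}
\def\Bc{{\mathcal B}}
\def\Kc{{\mathcal K}}

\begin{document}

\title{$\Lambda(1)$-sets that are not $\Lambda(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $\Lambda(1)$-set of integers that is not a $\Lambda(2)$-set, answering a question that goes back to Rudin. More generally, for each $0<q\le 2$ we find a $\Lambda(0.52q)$-set that is not $\Lambda(q)$. The proof combines an energy inequality for homogeneous polynomials with a random selection of frequencies by congruences.
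\end{abstract}

\maketitle

\section{Description of the \texorpdfstring{$\Lambda(p)$}{Lambda(p)} problem below \texorpdfstring{$L^2$}{L2}}

Suppose that no trigonometric polynomial with frequencies in $E\subset\Z$ can place almost all of its $L^1$ mass on a small set. Must the same be true of its $L^2$ mass?

To make this precise, write $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$, and call a finite sum $f(x)=\sum_{n\in E}a_ne(nx)$ an $E$-polynomial. Given $0<p<\infty$, we say that $E$ is a $\Lambda(p)$-set if there is $0<p_0<p$ such that
\begin{equation}
\label{def}
\|f\|_{p}\lesssim \|f\|_{p_0}
\end{equation}
for all $E$-polynomials $f$. By H\"older's inequality, \eqref{def} then holds for every $p_0\in(0,p)$. In particular, a $\Lambda(q)$-set is also a $\Lambda(p)$-set for each $p<q$. These classes were introduced by Rudin \cite{Ru}, who asked whether they are distinct.

The simplest obstruction to \eqref{def} is constructive interference. If $E$ has $M$ elements in $[1,N]$, the sum of the corresponding exponentials has size $\sim M$ on an interval of length $\sim 1/N$. For $p>2$, comparing its $L^p$ and $L^2$ norms forces $M\lesssim N^{2/p}$. Bourgain proved that a random set of this size is typically $\Lambda(p)$, and deduced the following.

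\begin{te}[\cite{Bo}]
For each $2<p<q<\infty$ there is a $\Lambda(p)$-set that is not $\Lambda(q)$.
\end{te}

Rudin had obtained this for even $p$. Other proofs of the selection theorem were given by Talagrand \cite{Tal} and, recently, by Burstein, Iosevich and Krause \cite{BIK}.

When $p\le 2$ this test says nothing, since $M\le N^{2/p}$ holds automatically. The picture in this range is indeed different. Using Rosenthal's work \cite{Ro}, Bachelis and Ebenstein \cite{BE} showed that for $1\le p<2$ each $\Lambda(p)$-set is $\Lambda(p+\epsilon)$ for some $\epsilon>0$. Hare \cite{Ha} gave an elementary proof that covers all $0<p<2$. These results leave open the possibility that the improvement always continues up to $2$, so that all the classes with $p\le 2$ coincide. We refer to \cite{Bo3} for background.

\begin{qu}
\label{q}
\leavevmode
\begin{itemize}
\item Q1. Is every $\Lambda(1)$-set a $\Lambda(2)$-set?
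\item Q2. Given $0<p<q\le 2$, is there a $\Lambda(p)$-set that is not $\Lambda(q)$?
\end{itemize}
\end{qu}

We know of no earlier example of a set that is $\Lambda(p)$ for some $p>0$ but is not $\Lambda(2)$. The selection theorems that compare the $L^1$ and $L^2$ norms, such as those in \cite{GMPT} and \cite{BIK2}, concern large subsets of a finite system. Their constants grow with the size of the system, and they do not separate any two classes.

Our main result answers Q1 in the negative.

\begin{te}
\label{main}
For each $0<q\le 2$ there is a set $E\subset\Z$ that is $\Lambda(0.52q)$ but not $\Lambda(q)$.
\end{te}

Thus some $\Lambda(1)$-set is not $\Lambda(2)$, some $\Lambda(1/2)$-set is not $\Lambda(1)$, and infinitely many of the classes with $p\le 2$ are distinct. There is also a consequence in Banach space theory.

\begin{co}
\label{refl}
The space $L^1(\T)$ has a closed translation invariant subspace that is reflexive but not isomorphic to a Hilbert space.
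\end{co}

For small exponents, the factor $0.52$ can be replaced with any number less than $1$.

\begin{te}
\label{small}
For each $\epsilon>0$ there is $p_\epsilon>0$ with the following property. For each $0<p<p_\epsilon$ there is a set $E\subset\Z$ that is $\Lambda(p)$ but not $\Lambda((1+\epsilon)p)$.
\end{te}

We do not answer Q2 for all pairs of exponents. For example, we do not decide whether $\Lambda(3/2)$ implies $\Lambda(2)$.
\smallskip

Our strategy has a loose parallel in the work of Demeter, Jung and Ryou \cite{DJR}, which builds on \cite{Bo2}. They produce maximal $\Lambda(p)$-sets on manifolds, for $p>2$, in two moves. The first is a restriction or decoupling inequality, valid for all sums with frequencies in a structured set. The second is a random thinning of this set, at a density dictated by the peak that constructive interference creates. Both moves have to be changed below $L^2$.

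Our structured sets are the slices $h_1+\ldots+h_n=d$ of the positive orthant in $\Z^n$, with $n\to\infty$. The role of the restriction estimate is played by an inequality for the smoothness of $|f|^{p/2}$, which improves as $p$ decreases. For the thinning, independent selectors are not suitable. Heuristically, they turn a peak into a lower peak plus evenly spread noise, and for $p\le2$ the noise dominates. We select instead by one random congruence modulo a prime $Q$. This replaces the peak with $Q$ translates of it, and adds no noise. If the translates cover only a small part of the torus, the $\Lambda(q)$ property fails. At the same time, the congruence confines the frequencies of $|f|^{p/2}$ to a sparse lattice. A smooth function with such frequencies cannot concentrate, and this gives the $\Lambda(p)$ property for smaller $p$.

Several ingredients have known antecedents. The smoothness inequality combines the Dirichlet principle with the Hardy--Stein identity \cite{St}; see \cite{Ca} for a Gaussian relative. Khot and Naor \cite{KN} used the Poincar\'e inequalities that hold on quotients by codes and lattices with no short dual vectors. Averaging over congruence lattices is the Minkowski--Hlawka method, as in \cite{Lo}, and our use of linear independence is modelled on the list decoding argument of Zyablov and Pinsker \cite{ZP}. The heavy tails of a sum of many random products are familiar from the random energy model, see \cite{De} and \cite{BBM}. Apart from classical facts, the proofs below are self-contained.
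\smallskip

Section \ref{s2} introduces our sets, and reduces their $\Lambda(p)$ property to the $\Lambda(4)$ property of the short vectors in a lattice. In Section \ref{s3} we build the concentrated polynomials and prove Theorem \ref{main}. Section \ref{s4} treats small exponents. The probabilistic estimates are proved in Section \ref{s5}.

\section{A general criterion for the \texorpdfstring{$\Lambda(p)$}{Lambda(p)} property}
\label{s2}

It is convenient to work with infinitely many variables, and to return to $\Z$ at the end. Let $\Ic$ be a countable set, and let $\Z^{(\Ic)}$ be the group of finitely supported integer sequences $h=(h_i)_{i\in\Ic}$. We identify $h$ with the character $z^h=\prod_iz_i^{h_i}$, where $z_i=e(x_i)$. All $L^p$ norms are taken with respect to the Haar probability measure on the relevant torus. The definition of $\Lambda(p)$-sets carries over with no change.

Fix weights $\lambda_i>0$ and a subgroup $H$ of $\Z^{(\Ic)}$. For $t>0$ write
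$$\|h\|=\sum_i\lambda_i|h_i|,\qquad \Delta_t=\{h\in\Z^{(\Ic)}:\;h_i\ge 0\text{ for each }i,\;\|h\|\le t\}.$$
We partition $\Delta_t$ into \emph{cells}. Two points $h,h'$ lie in the same cell if
$$h-h'\in H\quad\text{and}\quad\|h\|=\|h'\|.$$
For each cell $C$ and each integer $m\ge 1$ we introduce a new variable $y_{C,m}$ on the unit circle. Our sets are the following sets of characters of the enlarged torus,
$$E_t=\{y_{C,m}z^h:\;C\text{ is a cell of }\Delta_t,\;h\in C,\;m\ge 1\}.$$

Let $\Vc_t$ consist of all finite sums $V=\sum_j|f_j|^2$, where each $f_j$ is a polynomial with frequencies in a single cell of $\Delta_t$. The same cell may be used more than once.

\begin{lem}
\label{dict}
Let $0<p_0<p<\infty$. The set $E_t$ is $\Lambda(p)$ if and only if
$$\|V^{1/2}\|_p\lesssim\|V^{1/2}\|_{p_0}\quad\text{for all }V\in\Vc_t.$$
\end{lem}
\begin{proof}
An $E_t$-polynomial has the form $f=\sum_{C,m}y_{C,m}f_{C,m}(z)$, where $f_{C,m}$ has frequencies in $C$. The function $V=\sum_{C,m}|f_{C,m}|^2$ is in $\Vc_t$, and each element of $\Vc_t$ arises in this way. Khintchine's inequality in the variables $y_{C,m}$ gives $\|f\|_s\sim_s\|V^{1/2}\|_s$ for each $0<s<\infty$.
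\end{proof}

The next inequality is our substitute for a restriction estimate. Its constant does not depend on the number of variables, and is proportional to $p$.

\begin{lem}
\label{energy}
Let $V\in\Vc_t$ and $p,\epsilon>0$. The function $g=(\epsilon+V)^{p/4}$ has all its frequencies in $H$, and
$$\sum_h\|h\|\,|\widehat g(h)|^2\le\frac{pt}{4}\|g\|_2^2.$$
\end{lem}
\begin{proof}
Write $V=\sum_j|f_j|^2$. Since each cell lies in a coset of $H$, the frequencies of $V$ are in $H$. The same is true for each polynomial in $V$, and thus, by uniform approximation, for $g$.

The $f_j$ are algebraic polynomials. So the formula $G=(\epsilon+\sum_j|f_j|^2)^{p/4}$ extends $g$ to a smooth positive function of finitely many complex variables $z_i=r_ie(x_i)$.

Fix $i$, and freeze the other variables on the unit circle. The logarithm of a sum of squared moduli of holomorphic functions is subharmonic. Hence $\psi=\log G$ is subharmonic in $z_i$, and
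$$\Delta (G^2)=e^{2\psi}(4|\nabla\psi|^2+2\Delta\psi)\ge 4|\nabla G|^2.$$
Let $c_k$ be the Fourier coefficients of $g$ in the variable $x_i$. The harmonic extension of $g$ to the unit disc $\D$ has Dirichlet integral $2\pi\sum_k|k||c_k|^2$. The Dirichlet principle and Green's formula give
$$\sum_k|k||c_k|^2\le\frac1{2\pi}\int_\D|\nabla G|^2\le\frac1{8\pi}\int_\D\Delta (G^2)=\frac14\int_0^1\partial_{r_i}(G^2)\Big|_{r_i=1}dx_i.$$
We integrate over the other variables, multiply by $\lambda_i$ and sum over $i$. This gives
\begin{equation}
\label{sumi}
\sum_h\|h\|\,|\widehat g(h)|^2\le\frac14\int\sum_i\lambda_i\partial_{r_i}(G^2),
\end{equation}
where the integral is over the torus.

All frequencies of $f_j$ have the same norm $t_j\le t$. Therefore $f_j((s^{\lambda_i}z_i)_i)=s^{t_j}f_j(z)$ for $s>0$. Differentiating at $s=1$ shows that $\sum_i\lambda_i\partial_{r_i}|f_j|^2=2t_j|f_j|^2$ on the torus. It follows that
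$$\sum_i\lambda_i\partial_{r_i}(G^2)=\frac p2(\epsilon+V)^{\frac p2-1}\sum_j2t_j|f_j|^2\le pt\,g^2.$$
It remains to insert this in \eqref{sumi}.
\end{proof}

This leads to the following criterion.

\begin{pr}
\label{crit}
Assume that $X=\{h\in H:\;\|h\|\le1\}$ is a $\Lambda(4)$-set. Then $E_t$ is a $\Lambda(p)$-set for each $t>0$ and each $0<p<4/t$.
\end{pr}
\begin{proof}
Let $V\in\Vc_t$, let $g$ be as in Lemma \ref{energy}, and write $g_X=\sum_{h\in X}\widehat g(h)z^h$. This is a finite sum, since $g$ depends on finitely many variables. Each frequency of $g$ outside $X$ has norm greater than $1$. So the lemma gives
$$\|g_X\|_2^2\ge(1-\frac{pt}4)\|g\|_2^2.$$
On the other hand, our hypothesis implies that
$$\|g_X\|_2^2=\int g\,\overline{g_X}\le\|g\|_{4/3}\|g_X\|_4\lesssim\|g\|_{4/3}\|g_X\|_2.$$
Thus $\|g\|_2\lesssim\|g\|_{4/3}$, with a constant independent of $V$ and $\epsilon$. Letting $\epsilon\to0$ we find that $\|V^{1/2}\|_p\lesssim\|V^{1/2}\|_{2p/3}$. We conclude using Lemma \ref{dict}.
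\end{proof}

Two extreme cases show what is required of $H$.
\smallskip

\textbf{Example 1:} If $H=\{0\}$, the cells are singletons and each $V\in\Vc_t$ is constant. Then $E_t$ is $\Lambda(p)$ for every $p$.
\smallskip

\textbf{Example 2:} Let $H=\Z^{(\Ic)}$, and assume that for each $n$ there are $2n$ variables $z_1,\ldots,z_{2n}$ of weight $1/n$. The products $\prod_{i\le n}|z_{2i-1}+z_{2i}|^2$ belong to $\Vc_1$, and the ratio between any two of their $L^p$ norms is exponential in $n$. Then $E_1$ is not $\Lambda(p)$ for any $p>0$.
\smallskip

We will choose $H$ between these extremes. First we record the standard way of returning to the integers.

\begin{lem}
\label{transfer}
Let $E\subset\Z^{(\Ic)}$, and assume that each coordinate $h_i$ is bounded on $E$. Given finitely many exponents, there is $E'\subset\Z$ such that, for each of these exponents $p$, the set $E'$ is $\Lambda(p)$ if and only if $E$ is $\Lambda(p)$.
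\end{lem}
\begin{proof}
Let $\Sigma$ consist of the given exponents and their halves. We may assume that $\Ic=\{1,2,\ldots\}$, and that $|h_i|\le b_i$ on $E$. We choose positive integers $M_j$ inductively, starting with $M_1=1$.

Let $S_j$ be the space of trigonometric polynomials $F(s,x)$ on $\T^2$ of degree at most $\sum_{i<j}b_iM_i$ in $s$ and at most $b_j$ in $x$. As $M\to\infty$ we have $\int\Phi(s,Ms)ds\to\iint\Phi$, uniformly for $\Phi$ in any compact subset of $C(\T^2)$. Since $S_j$ has finite dimension, there is $M_j$ such that
$$e^{-2^{-j}}\iint|F|^p\le\int|F(s,M_js)|^pds\le e^{2^{-j}}\iint|F|^p$$
for all $F\in S_j$ and $p\in\Sigma$.

Let $f$ be an $E$-polynomial. We substitute $x_j=M_js$ one variable at a time, applying the last inequality with the later variables frozen. This shows that $f'(s)=f(M_1s,M_2s,\ldots)$ satisfies
$$\frac12\|f\|_p^p\le\|f'\|_p^p\le2\|f\|_p^p,\qquad p\in\Sigma.$$
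We take $E'=\{\sum_jM_jh_j:\;h\in E\}$, and note that each $E'$-polynomial is of the form $f'$.
\end{proof}

The lemma applies to $E_t$. Indeed, the exponent of $z_i$ is at most $t/\lambda_i$, and that of $y_{C,m}$ is at most $1$.

\section{Constructive interference; the answer to Question Q1}
\label{s3}

The proof of Theorem \ref{main} needs two more ingredients. The first is a homogeneous polynomial of low degree whose $L^q$ mass lies on a very small set. The numerical constants matter here, since $0.52$ is only slightly larger than $1/2$.

\begin{lem}
\label{peak}
There are $\tau\in(\frac13,1)$ and $\delta_0>0$ with the following property. Let $0<\delta<\delta_0$ and $0<q\le2$. For each large enough $n$ there is a homogeneous polynomial $P_n(z_1,\ldots,z_n)$ of degree at most $2.003\,n/(q\delta)$ such that
$$\|P_n\|_q=1,\qquad\|P_n\|_{\tau q}\le\Big(\frac{\delta}{1.249}\Big)^{n(\frac1{\tau q}-\frac1q)}.$$
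\end{lem}
\begin{proof}
We will take a homogeneous component of the product
$$F(z)=\prod_{i=1}^n\phi(z_i),\qquad\phi(\zeta)=(1-(1-\delta)\zeta)^{-3/q}.$$

Step 1. We estimate the norms of $\phi$. For $\sigma>1$ write
$$A_\delta(\sigma)=\int_0^1|1-(1-\delta)e(x)|^{-\sigma}dx,\qquad J(\sigma)=\int_\R(1+y^2)^{-\sigma/2}dy.$$
We have $|1-(1-\delta)e(x)|^2=\delta^2+4(1-\delta)\sin^2\pi x$. Substituting $2\pi x=\delta y$ for $|x|\le\frac12$ and using dominated convergence we get
\begin{equation}
\label{asym}
\lim_{\delta\to0}\delta^{\sigma-1}A_\delta(\sigma)=\frac{J(\sigma)}{2\pi}.
\end{equation}
The substitution $v=y(1+y^2)^{-1/2}$ gives
$$J(3)=2,\qquad J'(3)=\frac12\int_{-1}^1\log(1-v^2)dv=2\log2-2.$$
It follows that
$$\lim_{\tau\to1}\lim_{\delta\to0}\;\delta\Big(\frac{A_\delta(3)^\tau}{A_\delta(3\tau)}\Big)^{\frac1{1-\tau}}=\frac{2\pi}{J(3)}\exp\Big(\frac{3J'(3)}{J(3)}\Big)=\frac{8\pi}{e^3}=1.2512\ldots$$
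Note that $\|\phi\|_q^q=A_\delta(3)$ and $\|\phi\|_{\tau q}^{\tau q}=A_\delta(3\tau)$. So we may fix $\tau<1$ such that, for all small enough $\delta$ and all $q$,
\begin{equation}
\label{ratio}
\|\phi\|_{\tau q}\le\Big(\frac{\delta}{1.25}\Big)^{\frac1{\tau q}-\frac1q}\|\phi\|_q.
\end{equation}

Next, fix $\eta>0$ so small that $(1-\eta)^{-2}<e^{2.003\eta}$. Let $\rho=1+\eta\delta$ and $\phi_\rho(\zeta)=\phi(\rho\zeta)$. Since $1-(1-\delta)\rho=\delta(1-\eta+\eta\delta)$, the function $\phi_\rho$ is holomorphic near the closed unit disc. By \eqref{asym}, the ratio $\|\phi_\rho\|_q^q/\|\phi\|_q^q$ tends to $(1-\eta)^{-2}$ as $\delta\to0$. Also, $\rho^{2.003/\delta}\to e^{2.003\eta}$. Thus, for all small enough $\delta$ and all $q$,
\begin{equation}
\label{theta}
\theta:=\rho^{-\frac{2.003}{q\delta}}\,\frac{\|\phi_\rho\|_q}{\|\phi\|_q}<1.
\end{equation}
This determines $\delta_0$. For the rest of the proof, implicit constants may depend on $q$ and $\delta$, but not on $n$ or $d$.
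\smallskip

Step 2. Write $F=\sum_{d\ge0}F_d$, with $F_d$ homogeneous of degree $d$. If $\Psi$ is holomorphic near the closed unit disc and $s>0$, subharmonicity gives $|\Psi(\zeta)|^s\le\frac2{1-|\zeta|}\|\Psi\|_s^s$. Cauchy's estimate on the circle of radius $1-\frac1{d+1}$ then shows that $|\widehat\Psi(d)|^s\lesssim_s(d+1)\|\Psi\|_s^s$. We apply this to $\Psi(\zeta)=F(\zeta z)$ and to $\Psi(\zeta)=F(\rho\zeta z)$, and integrate over $z$ in the torus. We get
\begin{equation}
\label{coef}
\|F_d\|_{\tau q}\lesssim(d+1)^{\frac1{\tau q}}\|\phi\|_{\tau q}^n,\qquad\|F_d\|_q\lesssim(d+1)^{\frac1q}\rho^{-d}\|\phi_\rho\|_q^n.
\end{equation}

Let $D=2.003\,n/(q\delta)$ and $\bar q=\min(q,1)$. The second inequality in \eqref{coef} and \eqref{theta} imply that
$$\sum_{d>D}\|F_d\|_q^{\bar q}\lesssim n^{O(1)}(\theta^n\|F\|_q)^{\bar q}.$$
Since $\|F\|_q^{\bar q}\le\sum_d\|F_d\|_q^{\bar q}$, for large $n$ there is $d\le D$ with $\|F_d\|_q\ge n^{-O(1)}\|\phi\|_q^n$. We let $P_n=F_d/\|F_d\|_q$. The first inequality in \eqref{coef} and \eqref{ratio} give the desired bound, since replacing $1.25$ with $1.249$ absorbs the powers of $n$.
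\end{proof}

The second ingredient is probabilistic. For a prime $Q$ and $a\in\{0,\ldots,Q-1\}^n$ let
$$H_a=\{h\in\Z^n:\;a\cdot h\equiv0\pmod Q\}.$$
Given a polynomial $P$ on $\T^n$, let $P^{(c)}$ be the part of $P$ whose frequencies satisfy $a\cdot h\equiv c\pmod Q$. By orthogonality of the characters modulo $Q$,
\begin{equation}
\label{Va}
V_{a,P}(x):=\sum_{c=0}^{Q-1}|P^{(c)}(x)|^2=\frac1Q\sum_{k=0}^{Q-1}\Big|P\Big(x+\frac{ka}Q\Big)\Big|^2.
\end{equation}
When $0<s\le2$, the subadditivity of $u\mapsto u^{s/2}$ shows that for each $a$
\begin{equation}
\label{upper}
\|V_{a,P}^{1/2}\|_s\le Q^{\frac1s-\frac12}\|P\|_s.
\end{equation}
The following result is proved in Section \ref{s5}. We write $|h|_1=\sum_i|h_i|$.

\begin{te}
\label{prob}
Let $\omega$ be a large enough constant. For each $n$ let $Q$ be a prime with
$$(4.79\,\omega)^n\le Q\le2(4.79\,\omega)^n,$$
and let $a$ be uniformly distributed in $\{0,\ldots,Q-1\}^n$.
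\smallskip

\noindent(a) There is $K$, depending only on $\omega$, such that the following holds with probability tending to $1$ as $n\to\infty$. Each nonzero $h\in H_a$ satisfies $|h|_1>\omega n/2$, and has at most $K$ representations $h=h'+h''$ with $h',h''\in H_a$ and $|h'|_1,|h''|_1\le\omega n$.
\smallskip

\noindent(b) For each $0<q\le2$ there is $c_q>0$ such that the following holds for large $n$. If $P$ is a homogeneous polynomial of degree at most $n^2$ with
$$\|P\|_q=1\quad\text{and}\quad\int_{\{|P|^q\ge Q\}}|P|^q\ge\frac12,$$
then $\|V_{a,P}^{1/2}\|_q^q\ge c_qQ^{1-\frac q2}$ with probability at least $c_q$.
\end{te}

We now put the ingredients together.

\begin{pr}
\label{both}
For each $0<q\le2$ there are weights $\lambda_i$ and a subgroup $H$ such that
\smallskip

\noindent(a) $E_t$ is $\Lambda(p)$ whenever $pt<4$;

\noindent(b) $E_t$ is not $\Lambda(q)$ when $t=7.69/q$.
\end{pr}
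\begin{proof}
Step 1. Fix $\delta<\delta_0$ so small that Theorem \ref{prob} applies with $\omega=0.2605/\delta$. Choose the primes $Q=Q_n$ using Bertrand's postulate, and let $P_n$ be as in Lemma \ref{peak}. Since $4.79\times0.2605<1.248$, we have
$$\kappa_n:=Q_n\Big(\frac\delta{1.249}\Big)^n\to0.$$
It follows that
$$\int_{\{|P_n|^q<Q_n\}}|P_n|^q\le Q_n^{1-\tau}\|P_n\|_{\tau q}^{\tau q}\le\kappa_n^{1-\tau}\to0.$$
So part (b) of Theorem \ref{prob} applies to $P_n$. For each $n$ larger than some $n_0$, we may thus fix $a_n$ for which the conclusions of both parts hold.

We use a separate block of $n$ variables for each $n>n_0$, and give these variables the weight $1/(\omega n)$. That is,
$$\Z^{(\Ic)}=\bigoplus_{n>n_0}\Z^n,\qquad\|h\|=\sum_{n>n_0}\frac{|h^{(n)}|_1}{\omega n},\qquad H=\bigoplus_{n>n_0}H_{a_n}.$$

Step 2. We verify that $X=\{h\in H:\;\|h\|\le1\}$ is $\Lambda(4)$, using Rudin's counting argument. Each nonzero block of an element of $H$ contributes more than $1/2$ to its norm. So each element of $X$ has at most one nonzero block.

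Consider the representations $h=h'+h''$ of some $h\ne0$, with $h',h''\in X$. If $h$ has two nonzero blocks, there are at most two of them. If $h$ has one nonzero block, then $h'$ and $h''$ vanish outside this block, and there are at most $K$ of them. We may assume that $K\ge2$. For an $X$-polynomial $f$, the Cauchy--Schwarz inequality now gives
$$\|f\|_4^4=\sum_h\Big|\sum_{h'+h''=h}\widehat f(h')\widehat f(h'')\Big|^2\le\|f\|_2^4+K\|f\|_2^4,$$
where the first term accounts for $h=0$. Part (a) follows from Proposition \ref{crit}.
\smallskip

Step 3. Let $t=7.69/q$, and view $P_n$ as a function of the variables in the $n$th block. Its frequencies all have the same norm, which is at most
$$\frac{2.003}{q\delta\omega}=\frac{2.003}{0.2605\,q}<t.$$
Hence each $P_n^{(c)}$ has frequencies in a single cell of $\Delta_t$, and $V_n=V_{a_n,P_n}$ belongs to $\Vc_t$. Using \eqref{upper} with $s=\tau q$, our choice of $a_n$, and Lemma \ref{peak}, we find that
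$$\frac{\|V_n^{1/2}\|_{\tau q}}{\|V_n^{1/2}\|_q}\lesssim_q Q_n^{\frac1{\tau q}-\frac1q}\|P_n\|_{\tau q}\le\kappa_n^{\frac1{\tau q}-\frac1q}\to0.$$
By Lemma \ref{dict}, the set $E_t$ is not $\Lambda(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $t=7.69/q$ in Proposition \ref{both}. Since $0.52\times7.69<4$, the set $E_t$ is $\Lambda(0.52q)$ but not $\Lambda(q)$. Lemma \ref{transfer} gives a set of integers with the same two properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{refl}]
Let $E\subset\Z$ be $\Lambda(1.04)$ but not $\Lambda(2)$, and let $Y$ be the closure of the $E$-polynomials in $L^1(\T)$. The $L^1$ and $L^{1.04}$ norms are equivalent on $Y$, so $Y$ is reflexive.

Suppose that $Y$ has an equivalent norm given by an inner product. Averaging over translations, we may assume that this inner product is translation invariant. The exponentials $e(nx)$, $n\in E$, are then pairwise orthogonal and have norms $\sim1$. This gives $\|f\|_1\sim\|f\|_2$ for all $E$-polynomials, a contradiction.
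\end{proof}

\section{Small exponents}
\label{s4}

Proposition \ref{both} locates the critical exponent of $E_t$ only up to a constant factor. As $t\to\infty$, we can remove this factor without computing the exponent. The reason is that our classes are closed under taking powers.

\begin{proof}[Proof of Theorem \ref{small}]
Fix the weights and the subgroup given by Proposition \ref{both} for $q=2$, and write
$$\beta(t)=\sup\{p:\;E_t\text{ is }\Lambda(p)\}\in(0,\infty].$$
The function $\beta$ is nonincreasing, since $\Vc_t$ grows with $t$. Proposition \ref{both} shows that the number $c=\inf_{t>0}t\beta(t)$ lies in $[4,7.69]$.

Let $k$ be a positive integer. A sum of $k$ cells of $\Delta_t$ is contained in one cell of $\Delta_{kt}$. Thus $V^k\in\Vc_{kt}$ for each $V\in\Vc_t$. If $E_{kt}$ is $\Lambda(p)$, then Lemma \ref{dict} applied to $V^k$ gives $\|V^{1/2}\|_{kp}\lesssim\|V^{1/2}\|_{kp/2}$. So $E_t$ is $\Lambda(kp)$, and we conclude that
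$$\beta(kt)\le\frac{\beta(t)}k.$$

Given $t\ge s>0$, let $k=\lfloor t/s\rfloor$. Then
$$t\beta(t)\le t\beta(ks)\le\frac{k+1}k\,s\beta(s).$$
Letting $t\to\infty$ and taking the infimum over $s$ shows that $t\beta(t)\to c$.

Now let $t=c/(p\sqrt{1+\epsilon})$. As $p\to0$ we have $\beta(t)/p\to\sqrt{1+\epsilon}$. Hence $p<\beta(t)<(1+\epsilon)p$ for all small enough $p$. For these $p$, the set $E_t$ is $\Lambda(p)$ but not $\Lambda((1+\epsilon)p)$. It remains to apply Lemma \ref{transfer}.
\end{proof}

\begin{re}
We do not expect the factor $0.52$ to be optimal for these sets. The argument above shows that $\beta$ has only small multiplicative jumps when $t$ is large. To answer Q2 in full, it would suffice to prove that $\beta$ takes a dense set of values in $(0,2)$. We do not know how to do this.
\end{re}

\section{Probabilistic estimates}
\label{s5}

This section proves Theorem \ref{prob}. We use only one property of the random congruence. If $h^1,\ldots,h^j\in\Z^n$ are linearly independent modulo $Q$, then
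\begin{equation}
\label{indep}
\P(h^1,\ldots,h^j\in H_a)=Q^{-j}.
\end{equation}
We also need the following bound for the number of lattice points in an $l^1$ ball. For $v>0$,
\begin{equation}
\label{ball}
\#\{h\in\Z^n:\;|h|_1\le vn\}\le e^n\Big(\sum_{l\in\Z}e^{-|l|/v}\Big)^n\le(e(2v+1))^n.
\end{equation}

Write $B=\{h\in\Z^n:\;|h|_1\le\omega n\}$. If $Q$ were much larger than $(e(2\omega+1))^n$, then $H_a\cap B$ would typically be trivial. That choice would only give a factor close to $8\pi/e^4=0.46\ldots$ in Theorem \ref{main}, which is not enough for Q1. We take $Q$ smaller, and use the fact that most translates of $B$ have a much smaller intersection with $B$. Let
$$m(h)=\#\big(B\cap(h-B)\big).$$

\begin{lem}
\label{lens}
If $\omega$ is large enough, then for each $n$
$$\sum_{h\in\Z^n}m(h)^4\le R^5,\qquad\text{where }R=(1.76\,e\,\omega)^n.$$
\end{lem}
\begin{proof}
Let $u=8\omega/5$. For $l\in\Z$ we have
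$$w(l):=\sum_{k\in\Z}e^{-(|k|+|l-k|)/u}=e^{-|l|/u}\Big(|l|+1+\frac2{e^{2/u}-1}\Big)\le e^{-|l|/u}(|l|+1+u).$$
Each $k\in B\cap(h-B)$ satisfies $|k|_1+|h-k|_1\le2\omega n$. Therefore
$$m(h)\le e^{2\omega n/u}\prod_{i=1}^nw(h_i),\qquad\sum_hm(h)^4\le\Big(e^5\sum_{l\in\Z}w(l)^4\Big)^n.$$
Comparing with Riemann sums, we find that
$$\limsup_{u\to\infty}u^{-5}\sum_{l\in\Z}w(l)^4\le2\int_0^\infty(1+x)^4e^{-4x}dx=\frac{103}{64}.$$
Finally, $103/64=1.6093\ldots<1.6105\ldots=1.1^5$, and $1.1u=1.76\,\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prob} (a)]
Since $1.76e=4.7841\ldots$, we have $R/Q\le\gamma^n$ with $\gamma=1.76e/4.79<1$.
\smallskip

Step 1. Let $\Bc$ consist of the nonzero $h\in\Z^n$ such that $m(h)>R$ or $|h|_1\le\omega n/2$. By Lemma \ref{lens}, at most $R$ points are of the first kind. By \eqref{ball}, at most $(e(\omega+1))^n\le R$ points are of the second kind. Each $h\in\Bc$ satisfies $0<|h|_1\le2\omega n<Q$, so it is nonzero modulo $Q$. Using \eqref{indep} with $j=1$ we get
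$$\P(H_a\cap\Bc\ne\emptyset)\le2\gamma^n.$$

Step 2. Fix an integer $j$, depending only on $\omega$, such that $\gamma^je(4\omega+1)<1$. Suppose that $h^1,\ldots,h^j\in B$ are linearly independent over $\R$. The matrix they form has a nonzero $j\times j$ minor, which by Hadamard's inequality has size at most $(\omega n)^j$. For large $n$ this is less than $Q$, so the vectors are also linearly independent modulo $Q$.

Consider the event that for some $h$ with $m(h)\le R$, the set $H_a\cap B\cap(h-B)$ contains $j$ linearly independent vectors. Only those $h$ with $|h|_1\le2\omega n$ are relevant. By \eqref{indep} and \eqref{ball}, this event has probability at most
$$(e(4\omega+1))^nR^jQ^{-j}\le(\gamma^je(4\omega+1))^n\to0.$$

Step 3. Assume that neither of the two events above occurs, and let $h\in H_a$ be nonzero. Then $|h|_1>\omega n/2$ and $m(h)\le R$. The representations of $h$ that we need to count correspond to the points of $H_a\cap B\cap(h-B)$. These points lie in a subspace of $\R^n$ of dimension less than $j$. In the $l^1$ norm, they have size at most $\omega n$ and mutual distances greater than $\omega n/2$. The balls of radius $\omega n/4$ centered at these points are disjoint, and lie in the ball of radius $5\omega n/4$. Comparing volumes within the subspace shows that there are at most $K=5^j$ such points.
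\end{proof}

For part (b) we need to know that the average of $|P|^q$ over a fine grid is controlled by its integral.

\begin{lem}
\label{grid}
Let $0<q\le2$ and $Q\ge2^n$, with $n$ large enough. Let $P$ be a homogeneous polynomial in $n$ variables, of degree $d\le n^2$. Then for each $x\in\T^n$
$$\frac1{Q^n}\sum_{b\in\{0,\ldots,Q-1\}^n}\Big|P\Big(x+\frac bQ\Big)\Big|^q\le2e^2\|P\|_q^q.$$
\end{lem}
\begin{proof}
We may assume that $d\ge1$. Let $r=1-\frac1{d+1}$, so that $r^{-qd}\le e^2$. Let $\Kc_r(s)=\sum_lr^{|l|}e(ls)$ be the Poisson kernel. Homogeneity, together with the subharmonicity of $|P|^q$ in each variable, gives
$$|P(x)|^q\le r^{-qd}\int_{\T^n}|P(x')|^q\prod_{i=1}^n\Kc_r(x_i-x_i')dx'.$$
The average of $\Kc_r(s+b/Q)$ over $0\le b<Q$ is at most $\sum_lr^{|l|Q}=\frac{1+r^Q}{1-r^Q}$. Since $r^Q\le e^{-2^n/(n^2+1)}$, the $n$th power of this quantity is at most $2$ for large $n$.
\end{proof}

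\begin{proof}[Proof of Theorem \ref{prob} (b)]
Write
$$S(x)=\sum_{k=0}^{Q-1}\Big|P\Big(x+\frac{ka}Q\Big)\Big|^2,\qquad Z=Q^{\frac q2-1}\|V_{a,P}^{1/2}\|_q^q=\frac1Q\int S^{q/2}.$$
By \eqref{upper} we have $0\le Z\le1$. Since $S$ is invariant under translation by $a/Q$,
$$Z=\frac1Q\int_{\{S>0\}} S\cdot S^{\frac q2-1}=\int_{\{P\ne0\}}|P|^2S^{\frac q2-1}.$$

For $1\le k\le Q-1$, the vector $ka$ is uniformly distributed modulo $Q$. The subadditivity of $u\mapsto u^{q/2}$ and Lemma \ref{grid} show that for each $x$
$$\E\,S(x)^{q/2}\le|P(x)|^q+2e^2Q.$$
The function $u\mapsto u^{1-\frac2q}$ is convex and nonincreasing on $(0,\infty)$. If $|P(x)|^q\ge Q$, Jensen's inequality therefore gives
$$\E\,S(x)^{\frac q2-1}\ge\big(|P(x)|^q+2e^2Q\big)^{1-\frac2q}\ge(1+2e^2)^{1-\frac2q}|P(x)|^{q-2}.$$
We multiply by $|P(x)|^2$ and integrate over these $x$. Our hypothesis on $P$ implies that
$$\E Z\ge\frac12(1+2e^2)^{1-\frac2q}=:2c_q.$$
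Since $Z\le1$, it follows that $\P(Z\ge c_q)\ge c_q$.
\end{proof}

\end{document}
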